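# Sharp bounds for curve graph translation lengths: homology, Heegaard genus and normal generation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_{\mathcal C}(k,g)$ be the least asymptotic translation length on the curve graph among pseudo-Anosov maps of a closed genus $g$ surface that act trivially on a $k$-dimensional subspace of homology. We prove that $L_{\mathcal C}(k,g)\asymp (k+1)/g^2$ uniformly in $k$ and $g$, as conjectured by Baik, Kim and Wu. The lower bound holds in a stronger form, with the Heegaard genus of the mapping torus in place of its first Betti number. We also prove that a pseudo-Anosov map with translation length at most $1/(720(g-1))$ normally generates the mapping class group. This answers a question of Margalit.

## 1. Introduction

Let $S=S_g$ be a closed oriented surface of genus $g\ge2$, and let $d$ be the distance in its curve graph. For $f\in\operatorname{Mod}(S)$ and any curve $c$, put
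$$\ell(f)=\lim_{j\to\infty}\frac{d(c,f^jc)}{j}.$$
Let $M_f$ be the mapping torus of $f$. For a field $\mathbb F$, let $m_{\mathbb F}(f)$ be the dimension of the fixed space of $f$ in $H_1(S;\mathbb F)$. Thus $\dim H_1(M_f;\mathbb F)=m_{\mathbb F}(f)+1$. For $0\le k\le 2g$ define
$$L_{\mathcal C}(k,g)=\inf\{\ell(f): f\in \operatorname{Mod}(S_g)\text{ pseudo-Anosov},\ m_{\mathbb R}(f)\ge k\}.$$
The symbols $\lesssim$ and $\asymp$ hide absolute constants.

### Previous results

Gadre and Tsai [GT] proved $L_{\mathcal C}(0,g)\asymp 1/g^2$, and Baik and Shin [BS] proved $L_{\mathcal C}(2g,g)\asymp 1/g$. The main theorem of Baik, Kim and Wu [BKW, Theorem 1.1], combined with [BS] and monotonicity in $k$, gives
$$\frac1{g(2g-k+1)}\ \lesssim\ L_{\mathcal C}(k,g)\ \lesssim\ \min\Big\{\frac{k+1}{g\log g},\ \frac1g\Big\}.$$
To my knowledge these are the best previous bounds valid for all $k$ and $g$. For $\log g\le k\le g$ they differ by a factor of order $g$.

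Baik, Kim and Wu also proved an upper bound of order $k/g^2$ along a sequence of pairs $(k,g)$. They conjectured that this is always the true order [BKW, Conjecture 1.3], where $k$ must be read as $1$ when $k=0$. The analogous quantity for Teichmüller space has order $(k+1)/g$, by Agol, Leininger and Margalit [ALM].

A related question of Margalit [BKSW, Question 1.2] asks whether $\ell(f)\gtrsim 1/g$ for every pseudo-Anosov $f$ in a proper normal subgroup of $\operatorname{Mod}(S_g)$. This was known for the Torelli group [BS], and [BKW] gives an upper bound on the possible constant. The 2025 survey [BK] describes the question as wide open.

### New results

**Theorem A.** *For all $g\ge2$ and $0\le k\le 2g$,*
$$\frac{\max(k,1)}{1440\,g^2}\ \le\ L_{\mathcal C}(k,g)\ \le\ \frac{288\max(k,1)}{g^2}.$$
*The same bounds hold with any field in place of $\mathbb R$. For $g\ge20$, the upper bound is satisfied by a pseudo-Anosov $f$ with $m_{\mathbb F}(f)=k$ exactly, for every field $\mathbb F$.*

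This proves the conjecture of Baik, Kim and Wu. The lower bound comes from a stronger inequality. Write $\operatorname{hg}$ for Heegaard genus.

**Theorem B.** *Every pseudo-Anosov $f\in\operatorname{Mod}(S_g)$ satisfies*
$$\operatorname{rank}\pi_1(M_f)\ \le\ \operatorname{hg}(M_f)\ \le\ 1+1440\,g^2\,\ell(f).$$

Large translation distance is known to force large Heegaard genus and rank [BaS, BiS]. Theorem B goes in the converse direction.

**Theorem C.** *If $f\in\operatorname{Mod}(S_g)$ is pseudo-Anosov and $\ell(f)\le \dfrac1{720(g-1)}$, then $f$ normally generates $\operatorname{Mod}(S_g)$.*

This answers Margalit's question affirmatively. The Torelli group shows that the order $1/g$ is optimal.

### Method

We use a Markov partition with $n\le18(g-1)$ rectangles. Let $E$ be the exponent of its transition digraph, and let $\tau$ be the least size of a set of vertices meeting every directed cycle. In Sections 3–5 we prove
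$$\ell(f)\ge\frac1{2E},\qquad E\le 2n\Big(\frac n\tau+1\Big),\qquad \operatorname{hg}(M_f)\le\tau+1 .$$
The first inequality is a flat-geometry version of the nesting argument of Masur–Minsky [MM] and Gadre–Tsai [GT]. The second is in the spirit of the Dulmage–Mendelsohn bound for the exponent in terms of girth [DM]. The idea of simplifying a mapping torus along a Markov partition appears in [FLM].

The examples in Section 6 are inspired by Penner's [P2], but use several rings of handles rotating at slightly different speeds. Theorem C is proved in Section 7.

Besides standard surface theory [FLP] and Wielandt's bound (stated in Section 7), we use three published results.

* **Thurston–Penner** [Th, P1]. If multicurves $\{a_i\}$ and $\{b_j\}$ together fill a surface, then $\prod T_{a_i}\prod T_{b_j}^{-1}$ is pseudo-Anosov.
* **Fathi** [Fa]. If $\Phi\in\operatorname{Mod}(S)$ and the $\Phi$-orbit of a curve $\gamma$ fills $S$, then $T_\gamma^N\Phi$ is pseudo-Anosov for all but at most seven integers $N$.
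* **Lanier–Margalit** [LM, Lemma 2.3], credited there to Harvey and Korkmaz. Let $g\ge3$. If a nonseparating curve $c$ is disjoint from $\phi(c)$ and $[\phi(c)]\ne\pm[c]$, then $\phi$ normally generates $\operatorname{Mod}(S_g)$.

## 2. A small Markov partition

In Sections 2, 3, 5 and 7, $f$ is a pseudo-Anosov homeomorphism. Give $S$ the singular flat metric in which $f$ is affine, stretching the horizontal direction by $\lambda>1$ and the vertical direction by $\lambda^{-1}$.

Let $\Sigma$ be the set of singularities. Their cone angles are $p_x\pi$, with $p_x\ge3$ and $\sum(p_x-2)=4g-4$. Each of the two foliations therefore has
$$\nu=\sum p_x\le12(g-1)$$
separatrices. We use the following standard facts (see [FLP, Exposés 9 and 10] for the dynamics).

* Neither foliation has a closed leaf or a leaf joining two singularities, and every separatrix is dense.
* The map $f$ is topologically mixing.
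* The universal cover is CAT(0), so geodesics between two of its points are unique.

We recall the classical construction of a partition, since we need its details.

1. Let $V_0$ be the union of the initial segments $[0,1)$ of the vertical separatrices, parametrized by length.
2. Follow each horizontal separatrix until it first returns to $V_0$. Let $H$ be the union of these closed segments.
3. Follow each vertical separatrix to its first point of $H$ with parameter at least $1$. Let $V$ be the union of these closed segments.

Each of $H$ and $V$ is a disjoint union of stars, one centred at each singularity. Since $f(V_0)\subset V_0$, we have $f(H)\supset H$. An arm of $f(V)$ ends at its first point of $f(H)$ with parameter at least $1/\lambda$. Hence
$$f(H)\supset H,\qquad f(V)\subset V. \tag{1}$$

The set $H\cap V$ consists of $\Sigma$ and the $2\nu$ tips of the stars, and each tip is a T-junction. So the components of $S\setminus(H\cup V)$ have $2\nu+4\nu$ corners in total, all of angle $\pi/2$. Every component has a corner, because there are no closed leaves. By Gauss–Bonnet, every component is an open Euclidean rectangle. We call these components *the rectangles*. Their number $n=3\nu/2$ satisfies
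$$3\le n\le18(g-1). \tag{2}$$

A *strip* of a rectangle is an open subrectangle of full width. Let $R$ be a rectangle. By (1), $f(R)$ misses $H$ and has its vertical sides in $V$. The arms of $V$ end in $H$, so $V$ meets $f(R)$ in vertical segments of full height. Thus each component of $f(R)\setminus V$ is a strip of some rectangle $R'$.

Let $D$ be the digraph whose vertices are the rectangles, with one arrow $R\to R'$ for each such strip. Loops and multiple arrows are allowed. Induction on $t$ gives:

**(M)** *The components of $f^t(R)\setminus V$ are strips. Those lying in $R'$ correspond bijectively to the walks of length $t$ from $R$ to $R'$ in $D$.*

In particular, $f^t(R)$ meets $R'$ if and only if such a walk exists. By mixing, $D$ is *primitive*: for some $E\ge1$, every ordered pair of vertices is joined by a walk of length exactly $E$. The least such $E$ is the *exponent* of $D$. Walks of every greater length then also join every ordered pair.

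## 3. The exponent controls the translation length

**Proposition 3.1.** $\ell(f)\ge 1/(2E)$.

A *saddle connection* is a straight segment with endpoints in $\Sigma$ and interior disjoint from $\Sigma$. It *traverses* a rectangle or strip if it has an open subsegment in that rectangle or strip whose horizontal length is the full width. It *climbs* a rectangle if it has an open subsegment in the rectangle whose vertical length is the full height.

A saddle connection $\sigma$ is neither horizontal nor vertical. It therefore starts at a corner of some rectangle, enters that rectangle, and continues to one of the two opposite sides. So **every saddle connection traverses or climbs some rectangle**.

If $\sigma$ traverses $R$ and $t\ge0$, then $f^t\sigma$ traverses every strip of $f^t(R)\setminus V$. For $t\ll0$, the horizontal length of $f^t\sigma$ is too small for it to traverse a rectangle. For $t\gg0$, its vertical length is too small for it to climb one. We may therefore define
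$$\kappa(\sigma)=\min\{t\in\mathbb Z: f^t\sigma\text{ traverses some rectangle}\}.$$
Clearly $\kappa(f\sigma)=\kappa(\sigma)-1$.

**Lemma 3.2.** *If $\kappa(\sigma)>\kappa(\sigma')+2E$, then $\sigma$ and $\sigma'$ cross transversally at a nonsingular point.*

*Proof.* Put $t=\kappa(\sigma)-1$. Then $f^t\sigma$ traverses no rectangle, so it climbs some rectangle $R$.

The saddle connection $f^{\kappa(\sigma')}\sigma'$ traverses some rectangle $R'$. Since $t-\kappa(\sigma')\ge2E$, there are at least $n\ge3$ walks of length $t-\kappa(\sigma')$ from $R'$ to $R$: the vertex visited at time $E$ can be prescribed freely. By (M), $f^t\sigma'$ traverses three disjoint strips of $R$.

The middle strip stays a positive distance from the top and bottom of $R$. So the segment traversing it meets the climbing segment of $f^t\sigma$ at a point of $R$. The intersection is transverse, because $f^t\sigma$ does not traverse $R$. Now apply $f^{-t}$. ∎

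*Proof of Proposition 3.1.* Every essential simple closed curve has a flat geodesic representative made of saddle connections. Indeed, a closed geodesic that misses $\Sigma$ can be slid to the boundary of its cylinder.

Suppose that geodesic representatives of curves $a$ and $b$ cross transversally at a nonsingular point. Then two lifts to the universal cover cross there and meet nowhere else. Their endpoints at infinity are linked, so $i(a,b)>0$. This applies also when $a=b$.

Let $\kappa(a)$ be the maximum of $\kappa(\sigma)$ over all saddle connections $\sigma$ in geodesic representatives of $a$. By Lemma 3.2 and the previous paragraph, this maximum exists, and $|\kappa(a)-\kappa(b)|\le2E$ whenever $i(a,b)=0$. The affine map $f$ takes geodesics to geodesics, so $\kappa(fa)=\kappa(a)-1$. Hence
$$j=\kappa(a)-\kappa(f^ja)\le2E\,d(a,f^ja)$$
for all $j\ge1$. ∎

## 4. Exponents and feedback sets

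A *cycle* in a digraph is a closed directed walk of positive length with no repeated vertex other than its endpoints. A *feedback set* is a set of vertices meeting every cycle.

**Proposition 4.1.** *Let $D$ be a primitive digraph with $n$ vertices and exponent $E$. Let $\tau$ be the least size of a feedback set. Then*
$$E\le2n\Big(\frac n\tau+1\Big).$$

For a set $X$ of vertices, let $X^{(t)}$ be the set of endpoints of walks of length exactly $t$ that start in $X$.

**Lemma 4.2.** *Let $C$ be a cycle of length $l$, and let $Q\ge2n-l$. If $X$ is nonempty and does not contain all of $C$, then $|X^{(Q)}\cap C|>|X\cap C|$.*

*Proof.* Identify $C$ with $\mathbb Z/l$ so that its arrows are $x\to x+1$. Put $Y=X\cap C$.

If $Y$ is empty, walk from $X$ to $C$ in at most $n-l$ steps and then continue around $C$. This shows $X^{(Q)}\cap C\neq\emptyset$, as required.

Suppose that $Y$ is nonempty and the conclusion fails. Since $Y+Q\subset X^{(Q)}\cap C$, we then have $X^{(Q)}\cap C=Y+Q$. The set $Y$ is a nonempty proper subset of $\mathbb Z/l$. So its stabilizer under translation is $e\mathbb Z/l\mathbb Z$ for some divisor $e>1$ of $l$. We claim:

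$(*)$ *If a walk of length $t\le2(n-l)+1$ goes from $x\in C$ to $y\in C$, then $y\equiv x+t\pmod e$.*

To see this, start at any $u\in Y$. Go along $C$ to $x$ in $j\le l-1$ steps, follow the given walk, and then take $Q-j-t\ge0$ further steps along $C$. The endpoint is $u+Q+(y-x-t)$, and it lies in $Y+Q$. So $y-x-t$ stabilizes $Y$, which proves $(*)$.

For each vertex $w$, choose a walk of length $a(w)\le n-l$ from some $x(w)\in C$ to $w$. Choose also a walk of length $b(w)\le n-l$ from $w$ to some $y(w)\in C$. By $(*)$ we can define
$$\theta(w):=x(w)+a(w)=y(w)-b(w)\in\mathbb Z/e.$$
For an arrow $w\to w'$, apply $(*)$ to the walk from $x(w)$ through this arrow to $y(w')$. This gives $\theta(w')=\theta(w)+1$. So every closed walk has length divisible by $e$, contradicting primitivity. ∎

*Proof of Proposition 4.1.* Let $v$ lie on a shortest cycle, of length $s$. Choose a multiple $Q$ of $s$ with $2n-s\le Q<2n$, and put $X_j=\{v\}^{(jQ)}$. Since $v\in X_1$, we have $X_0\subset X_1\subset X_2\subset\cdots$.

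Let $J$ be the least index such that $X_J$ contains a whole cycle, say $C$. It exists by primitivity. For $j<J$, Lemma 4.2 shows that $X_{j+1}\setminus X_j$ meets every cycle. These are $J$ disjoint feedback sets, so $J\le n/\tau$.

Fix $z\in C$. For every $i\ge0$ there is a walk of length $JQ+i$ from $v$ to $z$: first go to the vertex $i$ steps before $z$ on $C$, and then follow $C$. Any vertex reaches $v$ in fewer than $n$ steps, and $z$ reaches any vertex in fewer than $n$ steps. By adjusting $i$, we can join any ordered pair of vertices by a walk of length exactly $JQ+2n$. Thus
$$E\le JQ+2n\le 2n(n/\tau+1).\qquad ∎$$

## 5. Feedback sets and the mapping torus

Return to the digraph $D$ of Section 2. Write
$$M=M_f=S\times[0,1]\,/\,(x,1)\sim(f(x),0),$$
and identify $S$ with $S\times\{0\}$.

**Proposition 5.1.** *If $\mathcal F$ is a feedback set of $D$, then $\pi_1(M)$ has rank at most $|\mathcal F|+1$, and $M$ has a Heegaard splitting of genus $|\mathcal F|+1$.*

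The second statement implies the first. We also prove the first directly, since it is all that Theorem A needs.

*Proof.* **A spine.** For each rectangle $R$, choose a closed horizontal segment $e_R$ that crosses $R$ from side to side and misses $H$. By (1), $f(e_R)$ also misses $H$.

Let $\Delta$ be a regular neighbourhood of the forest $H$, so thin that it misses all $e_R$ and $f(e_R)$. It is a disjoint union of discs. Let $B_R$ be the closed band obtained from the closed rectangle by removing thin collars of its two horizontal sides, with these collars contained in $\Delta$. Put
$$K=V\cup\bigcup_RB_R .$$

The set $K$ contains the connected set $S\setminus\Delta$. Every band meets $S\setminus\Delta$, and every star of $V$ meets a band. So $K$ is connected. It follows that $\pi_1(K)\to\pi_1(S)$ is onto and that the components of $S\setminus K$ are open discs. Moreover, $K$ contains all the $f(e_R)$ and deformation retracts to $V\cup\bigcup e_R$.

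Deleting $\mathcal F$ from $D$ leaves no cycle. Number the remaining vertices $R_1,R_2,\dots$ so that an arrow $R_i\to R_j$ implies $i<j$.

**Rank.** Extend $e_R$ at both ends inside $V$ to a path $\bar e_R$ between singularities. For $x\in\Sigma$, let $u_x$ be the path $\{x\}\times[0,1]$. The paths $\bar e_R$ and $u_x$ generate the fundamental groupoid $\pi_1(M,\Sigma)$.

If $\bar e_R$ goes from $x$ to $y$, then
$$\bar e_R\simeq u_x\cdot f(\bar e_R)\cdot u_y^{-1}.$$
Since $V$ is a forest and $f(V)\subset V$, the path $f(\bar e_R)$ is homotopic to a product of paths $\bar e_{R'}^{\pm1}$ with $R\to R'$. By downward induction on $i$, each $\bar e_{R_i}$ is therefore a word in the $u_x$ and the $\bar e_R$ with $R\in\mathcal F$.

These remaining generators are the edges of a connected abstract graph with $|\Sigma|$ vertices and $|\Sigma|+|\mathcal F|$ edges. Its fundamental group has rank $|\mathcal F|+1$ and surjects onto $\pi_1(M)$.

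**Heegaard genus.** Let $\mathcal V$ be the image of $V\times[0,1]$ in $M$. It collapses onto the closed orbits through $\Sigma$, so its regular neighbourhood $N_0$ is a union of solid tori.

A regular neighbourhood $N_1$ of $\mathcal V\cup K$ is obtained from $N_0$ by adding one 1-handle $h_R$ for each band $B_R$. It is connected. The exterior of $N_1$ is obtained from
$$(S\setminus\text{an open regular neighbourhood of }V)\times\text{interval}$$
by adding one 1-handle for each disc of $S\setminus K$. So this exterior is a handlebody.

The squares $e_R\times[0,1]$ have their boundaries in $\mathcal V\cup K$. Their interiors are disjoint from each other and from $\mathcal V\cup K$. They therefore give disjoint properly embedded discs $D_R$ in the exterior of $N_1$. The circle $\partial D_R$ runs over $h_R$ once along $e_R$. Along $f(e_R)$, it runs over $h_{R'}$ once for each arrow $R\to R'$. It runs over no other 1-handle.

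Let $N_2$ be $N_1$ with a 2-handle added along each $D_{R_i}$. By our numbering, $\partial D_{R_i}$ runs over $h_{R_i}$ exactly once, and $\partial D_{R_j}$ does not run over $h_{R_i}$ when $j>i$. So the pairs $(h_{R_1},D_{R_1}),(h_{R_2},D_{R_2}),\dots$ cancel in turn, giving
$$N_2\cong N_0\cup\bigcup_{R\in\mathcal F}h_R.$$
Since $N_2$ is connected, it is a handlebody of genus $|\mathcal F|+1$.

The exterior of $N_2$ is a handlebody cut along disjoint discs, so it is a union of handlebodies. Its boundary $\partial N_2$ is connected, so it is a single handlebody. ∎

*Proof of Theorem B.* Put $r=\operatorname{hg}(M_f)-1$. Proposition 5.1 gives $r\le\tau$, and the standard splitting of a surface bundle gives $r\le2g$. By Propositions 3.1 and 4.1 and inequality (2),
$$\ell(f)\ge\frac1{2E}\ge\frac{\tau}{4n(n+\tau)}\ge\frac{r}{4n(n+r)}\ge\frac{r}{4\cdot18g\cdot20g}=\frac r{1440g^2}.\qquad ∎$$

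The group $\pi_1(M_f)$ is not cyclic, and its rank is at least $m_{\mathbb F}(f)+1$. Hence $r\ge\max(m_{\mathbb F}(f),1)$. **This proves the lower bound in Theorem A**, over every field.

## 6. The upper bound

### 6.1. A filling lemma

Let $U_1,\dots,U_r\subset S$ be compact connected subsurfaces, each with one boundary component and genus between $2$ and $g-1$. Call the family *linked* if:

* the subspaces $H_1(U_i;\mathbb R)$ span $H_1(S;\mathbb R)$; and
* the graph joining $i$ to $i'$ whenever $H_1(U_i;\mathbb R)\cap H_1(U_{i'};\mathbb R)\ne0$ is connected.

**Lemma 6.1.** *Let $U_1,\dots,U_r$ be linked. Let $\gamma_i$ be an essential nonperipheral curve in $U_i$, and let $\psi_i$ be supported in $U_i$ and pseudo-Anosov there. Then for all large $j$, the curves $\psi_1^j\gamma_1,\dots,\psi_r^j\gamma_r$ fill $S$.*

*Proof.* Otherwise, for infinitely many $j$ there is an essential curve $c_j$ with $i(c_j,\psi_i^j\gamma_i)=0$ for all $i$. Pass to a subsequence along which $c_j$ converges projectively to a measured lamination $\mu$.

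The curves $\psi_i^j\gamma_i$ converge projectively to the attracting lamination $\lambda_i$ of $\psi_i$, which is minimal and fills $U_i$. By continuity, $i(\mu,\lambda_i)=0$ for all $i$.

Let $\mu_0$ be a minimal component of $\mu$. Let $Y$ be the subsurface that it fills, which is an annulus if $\mu_0$ is a closed curve. For each $i$, either $\mu_0$ has the same support as $\lambda_i$, or it misses the interior of the geodesic representative of $U_i$. So, up to isotopy, $Y$ equals $U_i$ or is disjoint from it. In particular $Y\ne S$. A component $c$ of $\partial Y$ is then an essential curve that can be isotoped off each $U_i$.

The class $[c]$ pairs trivially with every $H_1(U_i)$, so $c$ is separating. It splits $H_1(S)$ into two nonzero summands, and each $H_1(U_i)$ lies in one of them. Since the graph is connected, they all lie in the same summand. This contradicts the spanning condition. ∎

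We build $S$ from a sphere by removing disjoint discs and gluing in surfaces of positive genus with one boundary component. We call these surfaces *blocks*. The group $H_1(S)$ is the direct sum of the first homology groups of the blocks.

### 6.2. Rotating rings of blocks

**Proposition 6.2.** *Let $s\ge2$. Let $a_1/q_1,\dots,a_s/q_s$ be fractions in lowest terms lying in an interval $[\rho,\rho+w]$, where $0<w\le\frac12$. Assume $\gcd(q_1,q_2)=1$ and $q_2\ge3$. Let $h_i\ge1$ and $A_i\in\operatorname{Sp}(2h_i,\mathbb Z)$, and put $g=\sum q_ih_i$. Then there is a pseudo-Anosov $f\in\operatorname{Mod}(S_g)$ with*
$$\ell(f)\le8w\qquad\text{and}\qquad m_{\mathbb F}(f)=\sum_i\dim_{\mathbb F}\ker(A_i-I)\quad\text{for every field }\mathbb F.$$

*Proof.* Put $L=\lfloor1/(2w)\rfloor$, so that $L\ge1/(4w)$. Choose $\varepsilon>0$ with $(12L+4)\varepsilon<1/6$ and $4\varepsilon<1/q_i$ for all $i$.

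**The surface.** View the sphere as the cylinder $(\mathbb R/\mathbb Z)\times\mathbb R$, with coordinates $(\theta,y)$, together with two poles. For $1\le i\le s$ and $j\in\mathbb Z/q_i$, replace the disc of radius $\varepsilon$ about $(j/q_i,i)$ by a block of genus $h_i$. Call these $q_i$ blocks the $i$-th *ring*. The resulting surface $S$ has genus $g$. Extend $\theta$ over each block so that it stays within $\varepsilon$ of $j/q_i$.

**A shear.** Choose a continuous function $\omega:\mathbb R\to[\rho,\rho+w]$ that equals $a_i/q_i$ on $[i-\frac14,i+\frac14]$. The map
$$(\theta,y)\mapsto(\theta+\omega(y),y)$$
permutes the discs of each ring by translations, in a single cycle. Extend it to a homeomorphism $\Phi$ of $S$ that fixes the poles and whose first return map to one block of the $i$-th ring induces $A_i$ on homology. This is possible because the mapping class group of a block surjects onto the symplectic group. The fixed space of $\Phi_*$ is then isomorphic to $\bigoplus_i\ker(A_i-I)$.

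**Making it pseudo-Anosov.** Let $U$ be the part of $S$ corresponding to $[-2\varepsilon,2\varepsilon]\times[\frac12,s+\frac12]$. It contains one block of each ring and misses the other blocks. Its genus $\sum h_i$ lies between $2$ and $g-1$.

Every block lies in one of the subsurfaces $U_t=\Phi^t(U)$, $0\le t<q_1\cdots q_s$. By the Chinese remainder theorem, any block of the first ring and any block of the second ring lie in a common $U_t$. So the family $(U_t)$ is linked.

Choose an essential nonperipheral separating curve $\gamma_0$ in $U$ and a pseudo-Anosov map $\psi$ of $U$. Apply Lemma 6.1 to the curves $\Phi^t\gamma_0$ and the maps $\Phi^t\psi\Phi^{-t}$. For large $j$, the $\Phi$-orbit of the separating curve $\gamma=\psi^j\gamma_0\subset U$ fills $S$. By Fathi's theorem,
$$f=T_\gamma^N\Phi$$
is pseudo-Anosov for some $N$. Since $\gamma$ is separating, $f_*=\Phi_*$ on homology.

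**Translation length.** Represent $T_\gamma^N$ by a homeomorphism supported in $U$. It changes $\theta$ by at most $4\varepsilon$, whatever $\gamma$ and $N$ are. So every point $z$ other than the poles satisfies
$$\theta(fz)-\theta(z)\in[\rho-6\varepsilon,\ \rho+w+6\varepsilon]\pmod 1 .$$

Let $c$ be a nonseparating curve in a block of the first ring. Then $\theta(f^Lc)$ lies in an arc of length at most
$$2\varepsilon+L(w+12\varepsilon)\le\tfrac12+(12L+2)\varepsilon.$$
The complementary arc is longer than $\frac13+2\varepsilon$. Since $q_2\ge3$, some block of the second ring is disjoint from $f^Lc$. That block is also disjoint from $c$. Therefore $d(c,f^Lc)\le2$, and $\ell(f)\le2/L\le8w$. ∎

**Corollary 6.3.** *For $g\ge20$ and $0\le k\le g$, there is a pseudo-Anosov $f\in\operatorname{Mod}(S_g)$ with $m_{\mathbb F}(f)=k$ for every $\mathbb F$ and $\ell(f)\le288\max(k,1)/g^2$.*

*Proof.* Put $h=\max(1,\lceil k/2\rceil)$. Let $p$ be the largest number that is $1$ or prime and satisfies $ph\le\lceil g/2\rceil$. By Bertrand's postulate, $2ph>g/2$, so $1/p<4h/g$. Put $G=g-ph\ge\lfloor g/2\rfloor$. Then $G\ge10$ and $G\ge19g/40$.

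Take $q_1=p$ and $h_1=h$. All other rings have $h_i=1$.

*Case 1: $\gcd(p,G)=1$.* Take $s=2$ and $q_2=G$. Choose integers with $a_2p-a_1q_2=1$. The two fractions differ by $w=1/(pG)$.

*Case 2: $p$ is a prime dividing $G$.* Take $s=3$. Choose $q_2\in\{\lfloor G/2\rfloor,\lfloor G/2\rfloor+1\}$ prime to $p$, and put $q_3=G-q_2$. Choose integers with $a_2p-a_1q_2=1$, and put $a_3=a_1G/p-a_2$. Then $a_3p-a_1q_3=-1$. The three fractions span an interval of length
$$w=\frac1{pq_2}+\frac1{pq_3}=\frac{G}{pq_2q_3}\le\frac{G}{p(G^2/4-1)}\le\frac{25}{6pG}.$$

In both cases the fractions are in lowest terms, $\gcd(q_1,q_2)=1$, $q_2\ge3$ and $\sum q_ih_i=g$. Moreover,
$$w\le\frac9{pg}\le\min\Big\{\frac12,\frac{36h}{g^2}\Big\}.$$

Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, so that $\det(B-I)=-1$. Take $A_i=B$ for $i\ge2$. If $k=0$, take $A_1=B$. Otherwise let $A_1$ be the direct sum of $\lfloor k/2\rfloor$ identity matrices of size $2$, together with one copy of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ if $k$ is odd.

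Proposition 6.2 gives $m_{\mathbb F}(f)=k$ and $\ell(f)\le288h/g^2$. Finally, $h\le\max(k,1)$. ∎

### 6.3. Large fixed spaces

For $k=2g$, the order of magnitude in the next proposition is due to Baik and Shin [BS].

**Proposition 6.4.** *For $g\ge3$ and $g<k\le2g$, there is a pseudo-Anosov $f\in\operatorname{Mod}(S_g)$ with $m_{\mathbb F}(f)=k$ for every $\mathbb F$ and $\ell(f)\le4/(g-2)$.*

*Proof.* In the sphere $\mathbb R^2\cup\{\infty\}$, replace the disc of radius $\frac14$ about $(i,0)$ by a genus one block $Z_i$, for $1\le i\le g$. For $1\le i\le g-1$, let $U_i$ be the part of $S$ corresponding to $[i-\frac13,i+\frac43]\times[-1,1]$. It contains $Z_i$ and $Z_{i+1}$ and misses the other blocks. The family is linked, and $U_i\cap U_j=\emptyset$ for $|i-j|\ge2$.

Put $r=2g-k\le g-1$. For $i\le r$, let $\gamma_i$ be a nonseparating curve in $Z_i$. For $r<i\le g-1$, let $\gamma_i=\partial Z_i$. Let $\psi_i$ be a pseudo-Anosov map of $U_i$ that acts trivially on $H_1(S;\mathbb Z)$. The Thurston–Penner construction, applied to two separating curves that fill $U_i$, gives one.

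By Lemma 6.1, the curves $\delta_i=\psi_i^j\gamma_i$ fill $S$ for large $j$. So
$$f=\prod_{i\text{ odd}}T_{\delta_i}\ \prod_{i\text{ even}}T_{\delta_i}^{-1}$$
is pseudo-Anosov.

The classes $x_i=[\delta_i]=[\gamma_i]$ for $i\le r$ are pairwise orthogonal and belong to a symplectic basis. The other $\delta_i$ are null-homologous. Hence
$$f_*v=v+\sum_{i\le r}\pm\langle v,x_i\rangle x_i,$$
and $m_{\mathbb F}(f)=2g-r=k$.

Let $c$ be a nonseparating curve in $Z_1$. By induction, $f^L(c)\subset U_1\cup\dots\cup U_{2L-1}$ for $1\le L\le g/2$. For $L=\lfloor(g-1)/2\rfloor$, this set misses $Z_g$. Thus $d(c,f^Lc)\le2$, and $\ell(f)\le2/L\le4/(g-2)$. ∎

### 6.4. End of the proof of Theorem A

For $g\ge20$ and $k\le g$, use Corollary 6.3. For $g\ge 20$ and $k>g$, use Proposition 6.4 and the inequality $4/(g-2)\le288k/g^2$.

For $3\le g<20$, the example with $k=2g$ in Proposition 6.4 has $\ell(f)\le4/(g-2)\le288/g^2$. It serves for every $k$.

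For $g=2$, fix a separating curve $\beta$. Every curve is within distance $1$ of a separating curve, and the curve graph is connected with infinite diameter. So there is a separating curve $\beta'$ with $3\le d(\beta,\beta')\le5$. Then $T_{\beta'}T_\beta^{-1}$ is pseudo-Anosov, acts trivially on homology, and moves $\beta$ a distance at most $10<288/4$. ∎

## 7. Normal generation

We prove Theorem C, using the notation of Section 2. Suppose $\ell(f)\le1/(720(g-1))$. By (2) and Proposition 3.1,
$$E\ge20n.$$
Wielandt's bound [W] says that a primitive digraph on $n$ vertices has $E\le(n-1)^2+1$. So $n>18$, and hence $g\ge3$.

### Step 1. A pair of pants in three iterates of a rectangle

Some vertex $R$ of $D$ has two outgoing arrows, since $D$ is primitive and $n\geq3$. Complete these arrows to closed walks $C_1,C_2$ at $R$, each of length at most $n$. Then $C_1C_2$ and $C_2C_1$ are distinct closed walks of the same length $q\le2n$.

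By (M), a horizontal segment across $f^q(R)$ meets the vertical midline of $R$ at least twice. Take its subarc between two consecutive intersections, and close it up along the midline. This gives a simple closed curve $c\subset R\cup f^q(R)$. The curve is essential. Otherwise it would lift to two distinct geodesics with the same endpoints in the universal cover.

The open set
$$W=R\cup f^q(R)\cup f^{2q}(R)$$
is connected and contains $c$ and $f^q(c)$. These curves are not isotopic, since $f$ is pseudo-Anosov.

Take a compact connected subsurface of $W$ containing both curves, and add its complementary discs. The result is $\pi_1$-injective in $S$ and is neither a disc nor an annulus. Its interior therefore contains an embedded pair of pants whose three boundary curves are essential in $S$. Isotope these pants off the added discs, inside the enlarged subsurface. We obtain a pair of pants $P\subset W$ with essential boundary curves.

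### Step 2. Three disjoint translates

Let $\mathcal A$ be the set of lengths of closed walks at $R$, including $0$. It is closed under addition and contains $q$. By (M), a positive integer $t$ lies in $\mathcal A$ exactly when $f^t(R)\cap R\ne\emptyset$.

There are vertices $u,v$ joined by no walk of length $E-1$. Choose walks from $u$ to $R$ and from $R$ to $v$, of lengths $a,b\le n-1$. Then
$$N_0=E-1-a-b\ge18n+1$$
does not lie in $\mathcal A$.

The set $\mathcal A$ contains an odd number $o\le2n-1$. Indeed, an odd closed walk at $R$ exists by primitivity, and a shortest one visits each pair (vertex, parity of time) at most once.

Neither $N_0$ nor $N_0-o$ lies in $\mathcal A$. Let $N$ be the one that is even. Then $N>16n\ge8q$, and $N/2\notin\mathcal A$. Put
$$t=N/2-2q>2q.$$

For $|j|\le2$, the numbers $t+jq$ and $2t+jq$ are positive. They do not lie in $\mathcal A$, because adding a nonnegative multiple of $q$ turns them into $N/2$ and $N$ respectively. It follows that $W$, $f^t(W)$ and $f^{2t}(W)$ are pairwise disjoint.

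Put $\phi=f^t$. The pants $P_i=\phi^i(P)$, $i=0,1,2$, are then pairwise disjoint.

### Step 3. Applying the Lanier–Margalit criterion

Suppose that $f$ is not a normal generator. Then neither $\phi$ nor $\phi^2$ is one.

First suppose that a boundary curve $\delta$ of $P$ is separating. The curves $\delta$ and $\phi(\delta)$ are disjoint and not isotopic. They cut $S$ into three pieces $Y,Y_0,Y'$ of positive genus, with $\partial Y=\delta$ and $\partial Y'=\phi(\delta)$. The surface $\phi(Y)$ is either $Y'$ or $Y\cup Y_0$, and comparing genera shows that it is $Y'$. A nonseparating curve in $Y$ is therefore disjoint from its image and not homologous to it up to sign. By the Lanier–Margalit criterion, $\phi$ is a normal generator, a contradiction.

So all three boundary curves of $P$ are nonseparating. Let $a_0,b_0$ be two of them, with classes $\alpha,\beta\in H_1(S;\mathbb Z/2)$. The third has class $\alpha+\beta$. Hence $\alpha\ne0$ and $\beta\notin\{0,\alpha\}$. Put $a_i=\phi^i(a_0)$ and $b_i=\phi^i(b_0)$. The criterion, applied to $\phi$ and $\phi^2$, forces
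$$[a_i]=\alpha,\qquad [b_i]=\beta\qquad(i=0,1,2).$$

Each $a_i$ is nonseparating, while any two of them together separate $S$. So $a_0\cup a_1\cup a_2$ cuts $S$ into three pieces, each bounded by exactly two of these curves.

By Mayer–Vietoris, a mod $2$ class represented both in one piece and in the complement of that piece lies in $\{0,\alpha\}$. Hence $b_0,b_1,b_2$ all lie in the same piece.

However, $b_i$ is joined to $a_i$ through the interior of $P_i$, which misses $a_0\cup a_1\cup a_2$. That piece is therefore adjacent to all three curves $a_i$. This contradiction proves Theorem C. ∎
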